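# Zoll magnetic systems from arbitrary metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a one-parameter family of Zoll magnetic systems from every Riemannian metric on a closed oriented surface. The construction is a homeomorphism onto an open subset of the space of all Zoll magnetic systems. This subset contains every Zoll system near a constant-curvature one, and every Zoll system with a sufficiently strong field of bounded shape. It follows that the metrics admitting a Zoll magnetic function are $C^\infty$-dense in every conformal class. For nonpositively curved metrics, the family runs through all admissible field strengths. We also classify explicitly all rotationally symmetric Zoll systems on the torus. The main tool is the dispersionless Toda equation, which deforms a magnetic system without changing its orbit structure.

## 1. Introduction

Let $\Sigma$ be a closed connected oriented surface. All objects are smooth, and spaces of them carry the $C^\infty$ topology. A *magnetic system* is a pair $(g,b)$ consisting of a metric and a function. Its flow on the unit tangent bundle describes the unit-speed curves of geodesic curvature $b$. The system is *Zoll* if this flow has the same orbits as a free circle action.

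The Zoll property is preserved by $b\mapsto -b$ and by the rescalings $(g,b)\mapsto(c^2g,b/c)$. The *trivial* Zoll systems are those where $b$ and the Gaussian curvature $K$ are constant and $b^2+K>0$. We write $\mu_g$ for the area form, $\langle b\rangle$ for the mean of $b$, and $\chi=\chi(\Sigma)$.

Zoll systems are the local maximisers in the magnetic systolic inequality of Benedetti and Kang [BK]. Asselle and Benedetti [AB1] asked for explicit symmetric examples and for the local and global structure of the space $\mathcal Z$ of Zoll systems. They also asked whether every metric admits a Zoll magnetic function, a question raised in [BK] as well.

### Previous results

- For $b=0$ one has the Zoll metrics on $S^2$, studied by Zoll, Guillemin [Gu] and LeBrun–Mason [LM].
- Asselle and Benedetti [AB1] found rotationally symmetric examples on flat tori, for a countable set of field strengths.
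- Asselle, Benedetti and Berti [ABB] used a Nash–Moser scheme to construct infinite-dimensional families of symmetric examples near the trivial systems on $\mathbb T^2$.
- Bohr and Paternain [BP] used twistor theory to construct infinite-dimensional families near every trivial system, in every genus. They expect their family to fill a neighbourhood in the moduli space, but leave this open.
- If $b\not\equiv0$ and $(g,\lambda_nb)$ is Zoll for a sequence $\lambda_n\to\infty$, then $K$ and $b$ are constant [AB2].

Thus, to my knowledge, every known example in positive genus has a metric of constant or nearly constant curvature.

### New results

Consider the following evolution of magnetic systems:
$$\partial_tg=2b\,g,\qquad \partial_tb=-K-2b^2. \tag{T}$$
It amounts to $\partial_t^2g=-2Kg$ within a conformal class, a quasilinear wave equation for the conformal factor.

**Theorem 1.** *Any two time slices of a solution of* (T) *have smoothly orbit equivalent magnetic flows.*

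We say that a solution $(g_t,b_t)_{0<t<T}$ *issues from* the metric $h$ if $g_t/2t$ extends smoothly to $t=0$ with value $h$. Fix a reference metric $\hat g$. Let $|\cdot|_k$ and $\|\cdot\|_m$ denote the corresponding $C^k$ and $L^2$-Sobolev norms.

**Theorem 2 (main theorem).**

(a) *Exactly one maximal solution $(g_t,b_t)_{0<t<T(h)}$ of* (T) *issues from each metric $h$. Every slice $\Psi(h,t):=(g_t,b_t)$ is Zoll.*

(b) *The set $\{(h,t):0<t<T(h)\}$ is open, and $\Psi$ maps it homeomorphically onto an open subset of $\mathcal Z$.*

(c) *The image of $\Psi$ contains every trivial system with $b\ge0$, and hence every Zoll system near one.*

(d) *For each $M\ge1$ there is $\lambda_0>0$ such that the image of $\Psi$ contains every Zoll system satisfying*
$$g\ge \hat g/M,\quad |g|_{42}\le M,\quad b\ge\langle b\rangle/M,\quad |b|_{42}\le M\langle b\rangle,\quad \langle b\rangle\ge\lambda_0 .$$

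Part (c) establishes, for our parametrisation, the completeness that [BP] expect for theirs. The number 42 is not optimised.

**Corollary 3.** *The metrics admitting a Zoll magnetic function are $C^\infty$-dense in every conformal class on $\Sigma$. More precisely, for every metric $g$ and all small $r>0$ there is a Zoll system $(g^r,b^r)$, with $g^r$ conformal to $g$, such that in every $C^k$ norm*
$$g^r=g+O(r^\infty),\qquad b^r=\frac1r-\frac r4K_g+O(r^3).$$

Every Zoll system satisfies $\langle b\rangle^2\operatorname{area}(g)>-2\pi\chi$ (see [AB1, BK]). In nonpositive curvature our families cover this entire range.

**Theorem 4.** *If $K_h\le0$, then $T(h)=\infty$ and $\frac1{2t}\le b_t<\frac1t$. As $t$ runs through $(0,\infty)$, the quantity $\langle b_t\rangle^2\operatorname{area}(g_t)$ takes every value in $(-2\pi\chi,\infty)$.*

Finally, we solve the problem in the symmetric class of [AB1], with no smallness assumption. Let $G:\mathbb R\to\mathbb R$ have $\ell$-periodic derivative. For $a>0$ and $B\in\mathbb R$ put
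$$s_G=\frac1{2\pi}\int_0^{2\pi}G(B+a\sin\theta)\,d\theta,\qquad t_G=\frac a{2\pi}\int_0^{2\pi}G(B+a\sin\theta)\sin\theta\,d\theta .$$
Call an $\ell$-periodic graph $\Gamma=\{a=\alpha(B)\}$ *admissible* if $t_G$ is constant on $\Gamma$ and $\partial_at_G>|\partial_Bt_G|$ on $\Gamma$.

**Theorem 5.** *For admissible $\Gamma$, the system*
$$g=a^2(ds_G^2+dy^2),\qquad b\,\mu_g=dB\wedge dy$$
*on the torus $(\Gamma/\ell\mathbb Z)\times(\mathbb R/L\mathbb Z)$ is Zoll. Every Zoll system on $\mathbb T^2$ of the form $g=dx^2+a(x)^2dy^2$, $b=b(x)$, with $\langle b\rangle\ge0$, arises in this way. If $G'>0$, every positive level set of $t_G$ is admissible.*

**What remains open.** I do not decide whether *every* metric admits a Zoll function. For strong fields of bounded shape, Theorem 2 reduces this question to a two-point boundary problem for (T). At a flat metric, the linearisation of $h\mapsto g_t/2t$ in conformal directions is the Fourier multiplier $2J_1(r|\xi|)/(r|\xi|)$, with $r=\sqrt{2t}$. So that problem involves small divisors.

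**Sources of ideas.** Equation (T) is the hyperbolic dispersionless Toda (Boyer–Finley) equation, and also the hyperbolic geometric flow of Kong and Liu [KL]. Identity (2.2) below is a form of its classical Lax pair [Wa]. What seems to be new is reading one member of the pair as a magnetic flow. The Laplace transformation of magnetic Schrödinger operators [FV] is a discrete analogue. For trivial systems, the orbit equivalence of Theorem 1 appears in [BP]. Section 5 draws on the link between the Toda hierarchy and Hele-Shaw flow [MWZ], and on the use of biharmonic positivity by Hedenmalm and Shimorin [HS]. Section 6 uses the classical hodograph method.

## 2. Proof of Theorem 1

Identify the unit tangent bundle of any metric with the bundle $\mathbb S$ of oriented directions. In an isothermal coordinate $z=x+iy$, write $g=e^{2u}|dz|^2$ and let $\theta$ be the angle with $\partial_x$. The canonical frame on $\mathbb S$ consists of $V=\partial_\theta$ and
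$$\begin{aligned}X&=e^{-u}\big(\cos\theta\,\partial_x+\sin\theta\,\partial_y+(u_y\cos\theta-u_x\sin\theta)\,\partial_\theta\big),\\ H&=e^{-u}\big(-\sin\theta\,\partial_x+\cos\theta\,\partial_y-(u_x\cos\theta+u_y\sin\theta)\,\partial_\theta\big).\end{aligned}$$
It satisfies $[V,X]=H$, $[V,H]=-X$ and $[X,H]=KV$. The magnetic flow is generated by $F=X+bV$.

Suppose $\partial_tg=2bg$, that is, $\partial_tu=b$. Then $V$ does not depend on $t$, and
$$\partial_tX=-bX+(Hb)V,\qquad \partial_tH=-bH-(Xb)V. \tag{2.1}$$
On the product of $\mathbb S$ with the time interval, put $N=\partial_t-H$. We have
$$[\partial_t,F]=-bX+(Hb+\partial_tb)V,\qquad [-H,F]=KV-(Hb)V-bX.$$
Adding these gives
$$[N,F]=-2bF+(\partial_tb+K+2b^2)V. \tag{2.2}$$
Under (T) the last term vanishes, so the flow of $N$ maps $F$ to a positive multiple of $F$. Since $Nt=1$ and $\mathbb S$ is compact, this flow maps each time slice diffeomorphically onto every other. ∎

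## 3. Solutions issuing from a metric

Fix a background metric $g_0$, with Laplacian $\Delta=\operatorname{div}\nabla$ and curvature $K_0$. Write
$$t=\tfrac12r^2,\qquad g_t=r^2h_r,\qquad h_r=e^{2v}g_0,\qquad w=e^{2v},\qquad \varphi=\partial_rv .$$
Then $b_t=(1+r\varphi)/r^2$, so $(g_t,b_t)$ is a rescaling of $(h_r,\frac1r+\varphi)$. Since $Kg_t=(K_0-\Delta v)g_0$, equation (T) becomes
$$\partial_t^2(tw)=P(w):=\tfrac12\Delta\log w-K_0, \tag{3.1}$$
or equivalently
$$\partial_r\varphi+\frac3r\varphi=e^{-2v}(\Delta v-K_0)-2\varphi^2. \tag{3.2}$$

For $r>0$ we use the standard local theory of quasilinear wave equations [Ta, Ch. 16]. Smooth Cauchy data determine a unique smooth local solution, in both time directions. The solution continues as long as its Sobolev norms stay bounded. On compact subintervals of its lifespan, it persists and varies continuously under perturbation of the data and of $g_0$.

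For even $m\ge4$ let $\Lambda=(1-\Delta)^{m/2}$ and
$$E_m^2=1+\int_\Sigma\big(|\Lambda\varphi|^2+e^{-2v}|\nabla\Lambda v|^2+|\Lambda v|^2\big)\mu_{g_0}.$$

**Lemma 6.** *Let $v$ solve* (3.2) *on $[r,r']\subset(0,\infty)$, with $|v|_1+|\varphi|_0\le M$. Then*
$$E_m(r')\le e^{C(r'-r)}E_m(r),\qquad E_m(r)\le e^{C(r'-r)}(r'/r)^3E_m(r'). \tag{3.3}$$
*Here $C$ depends only on $m$, $M$, $|g_0|_{m+2}$ and a positive lower bound for $g_0$. In particular, a solution continues within $r>0$ as long as $|v|_1+|\varphi|_0$ stays bounded.*

*Proof.* The energy $E_m$ is comparable to $1+\|\varphi\|_m+\|v\|_{m+1}$. Applying $\Lambda$ to (3.2) gives
$$\partial_r\Lambda\varphi+\tfrac3r\Lambda\varphi=e^{-2v}\Delta\Lambda v+R,\qquad R=[\Lambda,e^{-2v}]\Delta v-\Lambda(e^{-2v}K_0+2\varphi^2).$$
In coordinates, the commutator is a sum of bounded multiples of terms $\partial^\alpha(\partial e^{-2v})\,\partial^\beta(\partial v)$ with $|\alpha|+|\beta|\le m$. For such indices Moser's product estimate reads
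$$\|\partial^\alpha f_1\,\partial^\beta f_2\|_0\le C\big(|f_1|_0\|f_2\|_m+|f_2|_0\|f_1\|_m\big).$$
Together with Moser's composition estimate [Ta, Ch. 13], it gives $\|R\|_0\le CE_m$.

Now differentiate $E_m^2$ and integrate by parts. The top-order terms cancel, leaving
$$\Big|\frac d{dr}E_m^2+\frac6r\int|\Lambda\varphi|^2\mu_{g_0}\Big|\le CE_m^2 .$$
Thus $-(6/r+C)E_m^2\le (E_m^2)'\le CE_m^2$, which integrates to (3.3). ∎

**Lemma 7.** *Let $v$ solve* (3.2) *on $(0,r_0]$, with $\varphi$ bounded in every $C^k$. Then $v$ extends smoothly to $t=0$ as a function of $t$. Its derivatives are bounded in terms of the $C^k$ bounds on $v$ and $g_0$.*

*Proof.* The function $v$ extends continuously to $t=0$ with values in $C^\infty(\Sigma)$. By (3.1), $\partial_t(t^2\partial_tw)=tP(w)$. Moreover $t^2\partial_tw=r^3\varphi w/2\to0$. Hence
$$\partial_tw(t)=\int_0^1\sigma P\big(w(\sigma t)\big)\,d\sigma . \tag{3.4}$$
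So if $w$ is $C^j$ up to $t=0$ with values in $C^\infty(\Sigma)$, then it is $C^{j+1}$, with corresponding bounds. ∎

### Proof of Theorem 2(a)

*Existence.* Take $g_0=h$. Let $v^\delta$ solve (3.2) with $v=\varphi=0$ at $r=\delta>0$, so that $E_m(\delta)=1$. While $E_4\le2$, Sobolev embedding bounds $|v|_1+|\varphi|_0$.

By the first inequality in (3.3), there is $r_0>0$, independent of small $\delta$, such that $v^\delta$ exists on $[\delta,r_0]$ with $E_4\le2$. Every $E_m$ is then bounded there, uniformly in $\delta$.

By Arzelà–Ascoli, a subsequence converges as $\delta\to0$ to a solution on $(0,r_0]$ with $|\varphi|_k\le C_k$ and $|v|_k\le C_kr$ for all $k$. By Lemma 7, this solution issues from $h$.

*Uniqueness.* The difference $d$ of two such solutions satisfies
$$d_{rr}+\tfrac3rd_r=e^{-2v}\Delta d+c_1d+c_2d_r,$$
with $c_1,c_2$ bounded on compact time intervals. The energy $\mathcal E=\int(d_r^2+e^{-2v}|\nabla d|^2+d^2)\mu_h$ vanishes at $r=0$. The singular term only decreases it, so $\mathcal E'\le C\mathcal E$. Hence $d=0$.

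*The Zoll property.* Let $X^r,H^r,V$ be the frame of $h_r$. The vector fields
$$\hat N=rN=\partial_r-H^r,\qquad \hat F=r^2F=rX^r+(1+r\varphi)V$$
are smooth up to $r=0$, where $\hat F=V$. Since $N(r^2)=2$, identity (2.2) gives
$$[\hat N,\hat F]=r(2-2r^2b)F=-2\varphi\hat F .$$
By continuity this also holds at $r=0$. Let $\Phi_r:\mathbb S\to\mathbb S$ be the flow of $\hat N$ from time $0$ to time $r$. It maps the orbits of $V$, which are the fibres of $\mathbb S$, onto the magnetic orbits of $(g_t,b_t)$. So this system is Zoll. ∎

### First properties of $\Psi$

*The domain is open and $\Psi$ is continuous.* Let $h^n\to h$. Then $r_0$ and all the bounds above are uniform in $n$. By compactness and uniqueness, the solutions converge on $[0,r_0]$. Beyond $r_0$, use continuous dependence for the regular Cauchy problem.

*$\Psi$ is injective.* A slice determines its backward evolution. The number $t$ is the time this evolution takes to reach zero area, and $h=\lim_{\tau\to0} g_\tau/2\tau$.

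*The image is invariant under rescaling.* Indeed, $\Psi(ch,ct)=(c^2g_t,b_t/c)$ for $c>0$.

*The image contains the trivial systems.* Let $(g,b)$ be trivial with $b\ge0$, and put $D=\sqrt{b^2+K}$. The solution through $(g,b)$ is $(1+2b\tau-K\tau^2)g$. Going backwards, the scalar factor first vanishes at $\tau=-1/(b+D)$, where its derivative is $2D$. Thus $(g,b)=\Psi\big(Dg,\frac1{b+D}\big)$.

### Proof of Corollary 3

The Zoll system $\Psi(g,r^2/2)$ rescales to $(h_r,\frac1r+\varphi)$, and $h_r\to g$ as $r\to0$. This proves density.

For the refinement, take $g_0=g$ and $h=w_0g$. By (3.4), the solution has a Taylor expansion
$$w(t)\sim w_0+\sum_{j\ge1}t^jP_j(w_0),$$
where the $P_j$ are nonlinear differential operators and $P_1=P/2$. The remainders are uniform when $w_0$ ranges over a compact set of positive smooth functions.

The equation $w_0+\sum_j\tau^jP_j(w_0)=1$ can be solved recursively for a formal power series $w_0=1+O(\tau)$. By Borel's lemma, this series is the Taylor series of a smooth family $w_0^\tau$.

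Let $(g^r,b^r)$ be the rescaling of $\Psi(w_0^\tau g,\tau)$, where $\tau=r^2/2$. Then $g^r=g+O(r^\infty)$ and
$$b^r-\frac1r=\frac{r\,\partial_tw}{2w}=-\frac r4K_g+O(r^3).\qquad∎$$

## 4. The converse

We now run (T) backwards from a given Zoll system. Lemma 6 allows high norms to grow like $r^{-3}$. The Zoll property persists by Theorem 1, and it forces a low norm to decay. Interpolation between these two bounds prevents blow-up.

The low-norm estimate quantifies the classical drift of a charged particle in a non-constant field; compare [AB2].

**Lemma 8.** *For each $M\ge1$ there are $C,r_M>0$ with the following property. Let $(g,b)$ be Zoll, with $g\ge\hat g/M$, $|g|_3\le M$, and $1/M\le rb\le M$ for some $0<r\le r_M$. Then*
$$|db|_0\le Cr\,(1+|db|_1).$$

*Proof.* All constants depend only on $M$.

*Step 1: every orbit closes after one turn.* Identify the unit bundles of $g$ and $\hat g$ by the positive self-adjoint bundle isometry. This preserves $V$, and $Z=V+b^{-1}X$ is $O(r)$-close to $V$ in $C^0$. By Gronwall's inequality, the flows of $Z$ and $V$ are $O(r)$-close for times in $[0,4\pi]$.

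For small $r$, therefore, no orbit of $Z$ has a period in $[\pi/2,3\pi/2]\cup\{3\pi\}$. In particular, all minimal periods exceed $3\pi/2$. The minimal period is continuous on the connected manifold $\mathbb S$. So if one orbit has period less than $3\pi$, then all orbits have minimal period $2\pi+O(r)$. It remains to find one such orbit.

If $\chi\ne0$, we use the Seifert–Fuller theorem [Se, Fu]: every smooth vector field sufficiently $C^0$-close to $V$ has a periodic orbit with period in $(\pi,3\pi)$.

Suppose $\Sigma=\mathbb T^2$. All prime orbits have the same class in $H_1(\mathbb S;\mathbb Z)=\mathbb Z^3$. A closed 1-form on $\Sigma$, viewed as a function on $\mathbb S$, has zero mean for the Liouville measure, which is $F$-invariant. Hence its common integral over the orbits is zero. So the orbit class is $n$ times the fibre class.

A global angle function satisfies $Z\theta=1+O(r)$, so $n>0$. The quotient of $H_1(\mathbb S;\mathbb Z)$ by the orbit class is the first homology of the orbit space, a closed orientable surface. This group is torsion-free, so $n=1$ and the period is $2\pi+O(r)$.

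*Step 2: the shape of an orbit.* Let $\gamma$ be a trajectory through a given point $x_0$. It has length $O(r)$, so it lies in one of finitely many fixed oriented charts. Translate the chart so that $x_0=0$.

In this chart, $\gamma$ has Euclidean curvature between $c/r$ and $C/r$. By Step 1 it has rotation index one. It therefore bounds a convex domain $D$ of diameter at most $Cr$ and area at least $cr^2$.

*Step 3: an almost Killing field.* Given a unit covector $\xi$ at $0$, put $\alpha_j=\xi_j+\Gamma_{ij}^k(0)\xi_kx^i$. Then
$$\nabla_i\alpha_j+\nabla_j\alpha_i=c_{ijl}x^l+O(|x|^2),$$
with bounded coefficients $c_{ijl}=c_{jil}$. Adding $-\frac14(c_{ijl}+c_{lji}-c_{ilj})x^ix^l$ to $\alpha_j$ removes the linear term. The dual vector field $Y$ is bounded in $C^1$, and the symmetric part of $\nabla Y$ is $O(r^2)$ on $D$.

*Step 4: the estimate.* Integrate the derivative of $\langle Y,\dot\gamma\rangle$ around $\gamma$. The curvature equation and the divergence theorem give
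$$\oint_\gamma\langle\nabla_{\dot\gamma}Y,\dot\gamma\rangle=\int_D\big(db(Y)+b\operatorname{div}Y\big)\mu_g .$$
Both the left side and $\int_Db\operatorname{div}Y\,\mu_g$ are $O(r^3)$. On $D$ we have $db(Y)=db_{x_0}(Y_{x_0})+O(r|db|_1)$. Dividing by the area of $D$ gives
$$|db_{x_0}(Y_{x_0})|\le Cr(1+|db|_1).$$
Since $x_0$ and $\xi$ were arbitrary, the lemma follows. ∎

### Proof of Theorem 2(d)

Let $\lambda=\langle b\rangle$ and $A=\operatorname{area}(g)$. Define
$$r_1=\frac2{\lambda+\sqrt{\lambda^2+2\pi\chi/A}},\qquad\text{so that}\qquad \lambda=\frac1{r_1}-\frac{\pi\chi r_1}{2A}.$$
If $\lambda_0$ is large, then $r_1$ is small and $r_1\lambda$ is close to $1$.

Take $g_0=g$ and solve (3.2) backwards from
$$v(r_1)=0,\qquad \varphi(r_1)=b-1/r_1.$$
By Theorem 1, the system $(h_r,\frac1r+\varphi)$ is Zoll as long as the solution exists. Until further notice, constants depend only on $M$.

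*The mean of $\varphi$.* Let $\mathcal A(r)=\int e^{2v}\mu_g$. By (3.2) and Gauss–Bonnet, $\mathcal A''+3\mathcal A'/r=-4\pi\chi$. So $r^3(\mathcal A'+\pi\chi r)$ is constant, and our choice of $r_1$ makes this constant zero. Thus
$$\int_\Sigma\varphi\,e^{2v}\mu_g=-\tfrac12\pi\chi r. \tag{4.1}$$

*A self-improving bound.* Suppose that at some $r\le r_1$ we have
$$|v|_3\le1,\qquad \frac1{2M}\le1+r\varphi\le2M,\qquad \|\varphi\|_{40}\le C_0r^{-3}. \tag{4.2}$$
Lemma 8 and (4.1) give $|\varphi|_0\le Cr(1+|\varphi|_3)$. By Sobolev embedding and interpolation,
$$|\varphi|_3\le C\|\varphi\|_5\le C\|\varphi\|_0^{7/8}\|\varphi\|_{40}^{1/8}\le Cr^{1/2}(1+|\varphi|_3).$$
If $r_1$ is small in terms of $M$ and $C_0$, it follows that
$$|\varphi|_3\le\tfrac12,\qquad |\varphi|_0\le Cr. \tag{4.3}$$

*Continuation to $r=0$.* The hypotheses give $E_{40}(r_1)\le C/r_1$. So (4.2), and hence (4.3), hold at $r_1$.

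Suppose that $|\varphi|_3\le1$ on $[r,r_1]$. Then the first two conditions in (4.2) hold at $r$, because $r_1$ is small. The third follows from the backward inequality in (3.3), with $C_0$ depending only on $M$. Therefore (4.3) holds at $r$, and it strictly improves the assumed bound.

By a continuity argument and Lemma 6, the solution exists on all of $(0,r_1]$ and satisfies (4.3) there.

*Smoothness at $t=0$.* Now allow constants to depend on $r_1$ and on higher norms of $(g,b)$. By (3.3), $\|\varphi\|_{4m}\le C_mr^{-3}$ for every $m$. Hence
$$\|\varphi\|_m\le C\|\varphi\|_0^{3/4}\|\varphi\|_{4m}^{1/4}\le C'_m .$$
By Lemma 7, the solution issues from $h=e^{2v(0)}g$. So $(r_1^2g,b/r_1)=\Psi(h,r_1^2/2)$, and after rescaling, $(g,b)=\Psi(h/r_1,r_1/2)$. ∎

This proof also shows that $\Psi^{-1}$ is continuous on the set of Zoll systems described in (d). Along a convergent sequence in that set, $r_1$ converges and all the bounds are uniform. So the solutions subconverge smoothly up to $t=0$, and injectivity of $\Psi$ identifies the limit.

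### Proof of Theorem 2(b) and (c)

Let $(g^n,b^n)$ be Zoll systems converging to $\Psi(h,t)$. For small $t_0=r_0^2/2<t$, the rescaling $(h_{r_0},\frac1{r_0}+\varphi)$ of $\Psi(h,t_0)$ satisfies the inequalities in (d) strictly, with $M$ depending only on $h$.

Evolve $(g^n,b^n)$ backwards for time $t-t_0$. For large $n$ this is possible by continuous dependence. The resulting systems are Zoll by Theorem 1, and they converge to $\Psi(h,t_0)$.

By (d), rescaling, and the preceding paragraph, they equal $\Psi(h^n,t^n)$ with $(h^n,t^n)\to(h,t_0)$. Therefore
$$(g^n,b^n)=\Psi(h^n,t^n+t-t_0).$$
So the image of $\Psi$ is open in $\mathcal Z$, and $\Psi^{-1}$ is continuous. The remaining assertions were proved in Section 3. ∎

## 5. Nonpositive curvature: proof of Theorem 4

Since $K_h\le0$, the universal cover $\tilde\Sigma$ is conformally $\mathbb C$ or the unit disc $\mathbb D$. On it write $h=\rho|dz|^2$ and $g_t=e^{2u}|dz|^2$. The function $\log\rho$ is subharmonic.

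Let $p(z,\theta,t)\in\tilde\Sigma$ be the base point of $\Phi_r^{-1}(z,\theta)$, where $\Phi_r$ is the lift of the flow from Section 3. Then $Np=Fp=0$. Moreover, $p$ is smooth in $r$ up to $r=0$, with
$$p=z+ir\rho^{-1/2}e^{i\theta}+O(r^2). \tag{5.1}$$

**Step 1: $p$ is the boundary value of a holomorphic disc.** Write $p=\sum_kp_k(z,t)e^{ik\theta}$. We have $Xp=-bVp$ and $Hp=\partial_tp$. Also
$$X-iH=2e^{-u+i\theta}(\partial_z+iu_z\partial_\theta),$$
and $X+iH$ is the conjugate operator. Comparing Fourier coefficients gives
$$(\partial_t+kb)p_k=2ie^{-u}\big(\partial_z-(k-1)u_z\big)p_{k-1}, \tag{5.2}$$
$$(\partial_t-kb)p_k=-2ie^{-u}\big(\partial_{\bar z}+(k+1)u_{\bar z}\big)p_{k+1}. \tag{5.3}$$

Combining (5.2) for $k=0$ with (5.3) for $k=-1$ yields $\partial_t(e^{2u}\partial_tp_0)=4\partial_z\partial_{\bar z}p_0$. So $d=p_0-z$ satisfies
$$\partial_r(e^{2v}d_r)+\tfrac1re^{2v}d_r=\Delta_hd,\qquad d=d_r=0\ \text{ at } r=0 .$$
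The singular term is again a damping term, so the usual energy estimate on backward cones gives $d=0$.

Now (5.3) shows, successively for $k=-1,-2,\dots$, that $e^{-ku}p_k$ does not depend on $t$. This quantity tends to $0$ as $t\to0$. Hence $p_k=0$ for all $k<0$. Equation (5.2) for $k=1$ and $k=2$ then gives
$$p_1=2ite^{-u},\qquad (\partial_t+2b)p_2=8te^{-2u}u_z. \tag{5.4}$$

Fix $z$ and set $f(\zeta,t)=\sum_{k\ge0}p_k\zeta^k$. This function is holomorphic in $\zeta\in\mathbb D$ and smooth on $\overline{\mathbb D}$. It takes values in $\tilde\Sigma$ by the maximum principle. A prime will denote $\partial_\zeta$.

**Step 2: the discs move by Hele-Shaw flow.** The 2-form $\omega=p^*\mu_h$ is $N$-invariant and has $N$ and $F$ in its kernel. In particular $\omega(\partial_t,V)=\omega(H,V)$. By (2.1) and the structure equations,
$$[N,H]=-bH-(Xb)V,\qquad [N,V]=bV-F.$$
Hence $N\big(\omega(H,V)\big)=0$. By (5.1), $\omega(\partial_t,V)\to1$ as $r\to0$. So $\omega(\partial_t,V)\equiv1$, which means
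$$\rho(f)\operatorname{Re}\big(\partial_tf\cdot\overline{\zeta f'}\big)=1\qquad\text{for }|\zeta|=1 .$$

In particular, $f'$ never vanishes on the unit circle. For small $t$ it has no zeros in $\overline{\mathbb D}$, by (5.1). By the argument principle it has none for any $t$. Put
$$q=\frac{\partial_tf}{\zeta f'},\qquad W=\rho(f)|f'|^2 .$$
Since $f(0,t)=z$, the function $q$ is holomorphic. On the circle, $\operatorname{Re}q=1/W$. Finally, $\log W$ is subharmonic, and hence so is $W$.

**Step 3: a mean value property.** Fix $t$ and a holomorphic polynomial $\psi$. For $0<\tau\le t$, solve $\partial_\tau\psi_\tau=\zeta q\,\psi_\tau'$ with $\psi_t=\psi$. The characteristics $\dot\zeta=-\zeta q$ point inwards along the circle and fix $0$. So $\psi_\tau$ is holomorphic on the whole disc, is bounded by $\max_{\overline{\mathbb D}}|\psi|$, and satisfies $\psi_\tau(0)=\psi(0)$.

The map $f$ satisfies the same transport equation. Thus the $\tau$-derivative of $\psi_\tau f^*\mu_h=\psi_\tau W\,dA$ is its Lie derivative along the vector field $\zeta q$. By Stokes' theorem,
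$$\frac d{d\tau}\int_{\mathbb D}\psi_\tau W\,dA=\oint\psi_\tau W\operatorname{Re}q\;d\theta=2\pi\psi(0).$$
Since $W\to0$ as $\tau\to0$, we obtain $\int_{\mathbb D}\psi W\,dA=2\pi t\,\psi(0)$ at time $t$. So $W-2t$ is orthogonal to all harmonic polynomials.

**Step 4: a priori bounds.** Solve $\Delta U=W-2t$ in $\mathbb D$, with $U=0$ on the circle. By Step 3 and Green's formula, $\partial_\nu U=0$ there too. Moreover $\Delta^2U=\Delta W\ge0$.

The Green function of $\Delta^2$ on the disc with these boundary conditions is positive [Bo]. Hence $U\ge0$, and on the circle $W-2t=\partial_\nu^2U\ge0$. It follows that $0<\operatorname{Re}q\le\frac1{2t}$ on $\overline{\mathbb D}$.

By (5.4), $q(0)=\partial_tp_1/p_1=\frac1t-b$. This proves $\frac1{2t}\le b<\frac1t$. Carathéodory's inequality gives $|q'(0)|\le2\operatorname{Re}q(0)\le1/t$. The coefficient of $\zeta^2$ in $\partial_tf=\zeta qf'$ gives
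$$\partial_tp_2=2q(0)p_2+q'(0)p_1 . \tag{5.5}$$

Suppose that $T=T(h)$ is finite. Let $z$ range over a compact fundamental domain and $t$ over $[T/2,T)$. Then $b$, $u$ and $p_1$ are bounded. By (5.5), so are $p_2$ and $\partial_tp_2$. By (5.4), so is $u_z$. Thus $|v|_1+|\varphi|_0$ stays bounded, and Lemma 6 continues the solution past $T$. This contradiction shows that $T(h)=\infty$.

Finally, let $A(t)=\operatorname{area}(g_t)$. Integrating (3.1) gives $A=2t\operatorname{area}(h)-2\pi\chi t^2$, and (T) gives $\int b_t\mu_{g_t}=A'/2$. Hence
$$\langle b_t\rangle^2A=-2\pi\chi+\operatorname{area}(h)^2/A .$$
Since $A$ runs through $(0,\infty)$, the last assertion follows. ∎

By (5.4), $g_t=4t^2|dz|^2/|f'(0)|^2$. So at each point, the Zoll metric $g_t$ is $t^2$ times the Poincaré metric of the immersed Hele-Shaw disc of $h$-area $2\pi t$ grown from that point.

## 6. Symmetric tori: proof of Theorem 5

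Write a symmetric system as $g=a^2(ds^2+dy^2)$, where $ds=dx/a$, and let $B(s)$ be a primitive of $a^2b$. We use the following facts from [AB1, §§2–3], valid for $\langle b\rangle\ge0$.

- The function $I=a\sin\theta-B$ is a first integral.
- A Zoll system satisfies $|da/ds|<dB/ds$.
- Under this inequality, each level of $I$ is a smooth closed curve in the $(x,\theta)$-cylinder, parametrised by $\theta$. The system is Zoll if and only if $S=\oint\cos\theta\,dx$ is the same on all these curves.

On the level $I=-c$ we have
$$S=2\int_{\theta=-\pi/2}^{\theta=\pi/2}a\cos\theta\,ds,\qquad B=c+a\sin\theta .$$

**A conservation law.** Let $s(a,B)$ and $t(a,B)$ solve the linear system
$$t_a=a\,s_B,\qquad t_B=a\,s_a\qquad(a>0). \tag{6.1}$$
Fix $c$. On the wedge $|B-c|\le a$, use the coordinates $(a,\theta)$ with $B=c+a\sin\theta$ and $|\theta|\le\pi/2$. Put
$$\eta=a\cos\theta\,ds-t\,d\theta .$$
We have $\cos\theta\,d(a\cos\theta)=da-\sin\theta\,dB$ and $a\cos\theta\,d\theta=dB-\sin\theta\,da$. Therefore
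$$a\cos\theta\;d\eta=\big(as_B+a\sin\theta\,s_a-t_a-\sin\theta\,t_B\big)\,da\wedge dB=0.$$

So $\eta$ is closed. It also restricts to zero on the sides $\theta=\pm\pi/2$. Hence its integral $Q(c)$ from one side to the other does not depend on the path. Along a line $a=\text{const}$,
$$Q(c)=\int_{-\pi/2}^{\pi/2}\big(a\,t_a\cos^2\theta-t\big)\,d\theta , \tag{6.2}$$
where $t$ and $t_a$ are evaluated at $(a,c+a\sin\theta)$. Along a graph $a=\alpha(B)$ with $|\alpha'|<1$ on which $t\equiv T$,
$$Q(c)=\tfrac12S-\pi T,\qquad t_B=-\alpha't_a,\qquad \frac{ds}{dB}=\frac{(1-\alpha'^2)\,t_a}a. \tag{6.3}$$

**Construction.** An integration by parts shows that $(s_G,t_G)$ solves (6.1). This solution is smooth up to $a=0$, where $t_G=0$. Letting $a\to0$ in (6.2) gives $Q\equiv0$.

On an admissible graph we have $|\alpha'|<1$ and $ds/dB>0$, so $|da/ds|<dB/ds$. By (6.3), $S\equiv2\pi T$. Hence the system is Zoll.

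If $G'>0$, then
$$\partial_at_G\pm\partial_Bt_G=\frac a{2\pi}\int_0^{2\pi}G'(B+a\sin\theta)(1\pm\sin\theta)\,d\theta\ge a\min G'>0.$$
So every positive level set is an admissible graph.

**Converse.** Given a symmetric Zoll system, put $T=S/2\pi$. The curve $s\mapsto(a(s),B(s))$ is a graph $\Gamma=\{a=\alpha(B)\}$ of some period $\ell$, with $|\alpha'|<1$.

The characteristics of (6.1) are the lines $B\pm a=\text{const}$. The two characteristics through any point with $a>0$ bound, together with $\Gamma$, a compact triangle in $\{a>0\}$. So the linear Cauchy problem with data $(s,T)$ on $\Gamma$ has a unique smooth solution on $\{a>0\}$. By uniqueness, $t$ and $s-\kappa B$ are $\ell$-periodic in $B$, for a suitable constant $\kappa$. By (6.3), $Q\equiv0$.

From (6.1), $t_{aa}-t_a/a=t_{BB}$. So the Fourier coefficients of $t$, indexed by $k\in\frac{2\pi}\ell\mathbb Z$, have the form
$$t_k=a\big(\beta_kJ_1(|k|a)+\gamma_kY_1(|k|a)\big)\quad(k\ne0),\qquad t_0=\tfrac12\kappa a^2+\gamma_0,$$
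where $J_n$ and $Y_n$ are the Bessel functions. As $a\to0$, we have $a\,t_k'\to0$, while $t_k$ tends to $\gamma_k$ times a nonzero constant. Taking Fourier coefficients in (6.2) and letting $a\to0$ shows that every $\gamma_k$ vanishes.

By (6.1), the Fourier coefficients $s_k$ of $s-\kappa B$ and the coefficients $t_k$ are therefore
$$s_k=G_kJ_0(ka),\qquad t_k=iG_k\,aJ_1(ka)\quad(k\neq0),$$
for some constants $G_k$, and $s_0=G_0$ is constant.

The functions $s$ and $t$ are smooth on the line $a=1$, and $J_0(k)^2+J_1(k)^2\ge c_0/(1+|k|)$ for some $c_0>0$. Hence $G_k$ decays rapidly. The smooth real function
$$G(x)=\kappa x+\sum_kG_ke^{ikx}$$
satisfies $(s,t)=(s_G,t_G)$. Since $ds/dB>0$ on $\Gamma$, (6.3) gives $t_a>|t_B|$ there. So $\Gamma$ is admissible. ∎

**Example.** For $G(x)=x+\delta\sin x$,
$$s_G=B+\delta J_0(a)\sin B,\qquad t_G=\tfrac12a^2+\delta\,aJ_1(a)\cos B .$$
If $J_1(\xi)=0$ and $|\delta J_0(\xi)|<1$, the line $a=\xi$ is admissible. These lines give the flat examples of [AB1]. For $0<|\delta|<1$, every other positive level of $t_G$ gives an explicit non-flat Zoll system.
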